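\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\f}{\varphi}
\newcommand{\ep}{\varepsilon}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title[Translates of submanifolds of Heisenberg groups]{The sharp regularity for equidistribution of submanifolds of Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\textsc{Abstract.}}
We consider submanifolds of the ideal boundary of a complex, quaternionic or octonionic hyperbolic space, and their translates under the geodesic flow of a quotient of finite volume. We prove that a $C^{1,1}$ submanifold equidistributes if and only if it gives no mass to the boundaries of closed totally geodesic submanifolds. The main tool is a sublevel estimate on the sets where the blow-up of a curve converges uniformly to a subgroup. The regularity is optimal for every lattice: with any weaker modulus of continuity for the derivative, all but an arbitrarily small part of a curve can collapse to a point along a sequence of times.
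\end{quote}

\tableofcontents

\section{Introduction}

This paper concerns the distribution of a submanifold pushed by the geodesic flow in a locally symmetric space of rank one. We look for the least smoothness that forces it to become uniformly distributed.

Large spheres equidistribute, as shown in \cite{Ran} and \cite{EM}. For curves in real hyperbolic manifolds the problem was solved by Shah, first in the analytic case \cite{Sh1} and then for curves of class $C^n$ in dimension $n$, under suitable geometric conditions \cite{Sh2}. In the last section of \cite{Sh1} he raised the question of extending these results to horospherical subgroups of other semisimple groups. For analytic curves this was carried out by P. Yang \cite{YP}, see also \cite{YL}. Smooth curves have been treated for $\mathrm{SL}_n(\R)$ in \cite{SY} and for products of groups $\mathrm{SO}(n,1)$ in \cite{Shin}, where the relevant horospherical subgroups are abelian.

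In the remaining spaces of rank one the horospherical subgroup is a Heisenberg group, which the flow expands at two different rates. To our knowledge, only analytic curves had been treated there. Which submanifolds equidistribute in these spaces, and how smooth must they be? We answer both questions.

Throughout, $\X$ is the hyperbolic space $H^n_{\mathbb C}$ or $H^n_{\mathbb H}$ with $n\ge2$, or $H^2_{\mathbb O}$. We denote by $G$ the identity component of its isometry group, by $\Gamma$ a lattice in $G$, and by $\mu$ the invariant probability measure on $G/\Gamma$. Let $G=KAN$ be an Iwasawa decomposition, where $K$ fixes $o\in\X$. We parametrize $A=\{a_t\}$ so that the Lie algebra of $N$ is
\[
\n=\n_1\oplus\n_2,\qquad \mathrm{Ad}(a_t)|_{\n_j}=e^{jt}.
\]
We identify $N$ with the complement of a point in $\partial\X$, sending $x\in N$ to $\lim_{t\to+\infty}x^{-1}a_{-t}o$. A {\em subsphere} is the boundary $\partial Y$ of a complete totally geodesic submanifold $Y\subsetneq\X$. We call it {\em $\Gamma$-closed} if the family of translates $\gamma Y$, $\gamma\in\Gamma$, is locally finite. A probability measure $\lambda$ on $N$ {\em equidistributes} if
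\[
\lim_{t\to+\infty}\int_N f(a_tx\Gamma)\,d\lambda(x)=\int_{G/\Gamma}f\,d\mu\qquad\text{for every }f\in C_c(G/\Gamma).
\]
Other base points of $G/\Gamma$ are covered by conjugating $\Gamma$. Our main result is the following

\begin{teo}\label{main}
Let $\Sigma\subset N$ be a $C^{1,1}$ submanifold of positive dimension, and let $\lambda$ be a probability measure on $\Sigma$ that is absolutely continuous with respect to its Riemannian volume. Then $\lambda$ equidistributes if and only if every $\Gamma$-closed subsphere is $\lambda$-null.
\end{teo}

No condition is imposed on higher derivatives, nor on the position of $\Sigma$ with respect to the horizontal distribution $x\mapsto\n_1\cdot x$. The theorem has the following geometric form.

\begin{cor}\label{geom}
Let $p\in\X$ and let $\lambda$ be an absolutely continuous probability measure on a $C^{1,1}$ submanifold of positive dimension of the unit sphere of $T_p\X$. Assume that, for each $\Gamma$-closed subsphere, the directions pointing to it form a $\lambda$-null set. Then the image of $\lambda$ in $\Gamma\backslash\X$ under $v\mapsto\exp_p(tv)$ converges to the normalized volume as $t\to+\infty$.
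\end{cor}

Lipschitz continuity of the derivative cannot be weakened in any way.

\begin{teo}\label{sharp}
Let $\omega:(0,1]\to(0,\infty)$ be nondecreasing, with $\omega(u)/u\to\infty$ as $u\to0$. For every lattice $\Gamma$, every $y_0\in G/\Gamma$ and every $\ep\in(0,1)$ there is a $C^1$ embedding $\f:[0,1]\to N$ with the following properties.
\begin{itemize}
\item[(i)] In exponential coordinates, $|\f'(s)-\f'(s')|\le C\omega(|s-s'|)$.
\item[(ii)] The curve meets every subsphere in a finite set.
\item[(iii)] There are a compact set $E$ with $|E|\ge1-\ep$ and times $t_k\to+\infty$ such that $a_{t_k}\f(s)\Gamma\to y_0$ uniformly for $s\in E$.
\end{itemize}
\end{teo}

In particular, Theorem~\ref{main} fails in $C^{1,\alpha}$ for every $\alpha<1$. This failure comes from the noncommutativity of $N$. Let $\Sigma_0$ be the closed set of points where the tangent space of $\Sigma$ is contained in the horizontal space. The next result shows that the only obstruction is the boundary of this set.

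\begin{teo}\label{holder}
Theorem~\ref{main} remains true for submanifolds of class $C^{1,\alpha}$, $\alpha>0$, provided that the boundary of $\Sigma_0$ in $\Sigma$ is $\lambda$-null.
\end{teo}

Let us describe the proof. By Fubini's theorem it suffices to consider curves. At almost every point, the blow-up of a $C^{1,1}$ curve is a one-parameter subgroup, contained in $\exp\n_1$ or in $\exp\n_2$ according to the degree of the point. This is a one-dimensional counterpart of the blow-up theorem of Magnani and Vittone \cite{MV}, from which we take the notion of degree and the use of intrinsic dilations. We need it also at points whose degree is not maximal. As in \cite{Sh1}, the blow-up makes the limit measures invariant under unipotent flows, so that Ratner's theorem applies.

The difficulty is to show that no mass accumulates on the singular sets of these flows. The usual method combines the linearization of Dani and Margulis \cite{DM} with the good functions of \cite{KM}, or with polynomial approximation on long intervals. In our situation the coordinates of the curve need not be good functions, and the blow-up converges at no definite rate. We use instead Lemma~\ref{key}, a sublevel estimate that needs only a first order expansion. It is applied at the time when a geodesic approaches a singular set, and is then summed over all such times. A different summation over scales, combined with linearization, appears in \cite{SW}.

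The last section contains the construction for Theorem~\ref{sharp}. It is reminiscent of Balogh's surfaces with large characteristic set \cite{Bal}, which also exist just below $C^{1,1}$. Unlike \cite{YL}, \cite{YP} and \cite{Shin}, we do not consider actions of $G$ on homogeneous spaces of larger groups.

\section{Preliminaries}

Lebesgue measure on $\R$ is denoted by $|\cdot|$. The letters $C$ and $c$ stand for positive constants that may change from line to line. We set $Q=\dim\n_1+2\dim\n_2$.

\subsection{Weights}
Let $\g$ be the Lie algebra of $G$ and let $V=\bigwedge\g$ be its exterior algebra. We equip $V$ with the $K$-invariant inner product induced by the Cartan involution. Then $V$ is the orthogonal sum of the spaces $V_i$, with $i\in\mathbb Z$ and $|i|\le Q$, on which $a_t$ acts as $e^{it}$. We write $y_+$ and $y_-$ for the components of $y\in V$ of positive and of negative weight. For $t\ge0$ we have
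\begin{equation}\label{scale}
\|(a_ty)_+\|\ge e^t\|y_+\|,\qquad e^{-Qt}\|y_-\|\le\|(a_ty)_-\|\le e^{-t}\|y_-\|,
\end{equation}
and the operators $a_{\pm t}$ have norm at most $e^{Qt}$. The next statement is an infinitesimal form of the basic lemma of \cite{Sh1}.

\begin{lem}\label{sl2}
If $X$ varies in a compact subset of $\n_j\setminus\{0\}$, then
\[
\|y_-\|\le C\max_{1\le k\le2Q}\|(X^ky)_+\|\qquad\text{for every }y\in V.
\]
\end{lem}

\begin{proof}
Write $a_t=\exp(tD)$. Since $G$ has rank one, $X$ belongs to an $\mathfrak{sl}_2$-triple with semisimple element $2D/j$, see \cite[Proposition 6.52]{Kn}. Hence, for $i>0$ and $k=2i/j$, the map $X^k:V_{-i}\to V_i$ is an isomorphism. The component of $X^ky$ in $V_i$ is the image of the component of $y$ in $V_{-i}$. Uniformity in $X$ follows by compactness.
\end{proof}

The following lemma rests on the convexity used by Kempf and Ness \cite{KN}. Related invariant theory was brought to this problem in \cite{YP}.

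\begin{lem}\label{sphere}
Let $\cD\subset V$ be a closed, discrete and $\Gamma$-invariant set, and let $v\in\cD$ not be fixed by $G$. Then $\{x\in N:(xv)_+=0\}$ has at most one point, or is contained in a $\Gamma$-closed subsphere.
\end{lem}

\begin{proof}
Define $F_v(g^{-1}o)=\|gv\|^2$. Every geodesic has the form $t\mapsto g^{-1}a_{-t}o$, and along it $F_v$ equals $\sum_ic_ie^{2it}$ with $c_i\ge0$. Thus $F_v$ is convex and analytic along geodesics, and $\log F_v$ is Lipschitz. The condition $(xv)_+=0$ means that $F_v$ is bounded on the rays ending at $x$.

Suppose that it holds at two points $x\ne x'$. Then $F_v$ is bounded, hence equal to a constant $b$, on the geodesic joining them. Along any ray ending at $x$ the distance from this geodesic tends to zero, so $F_v$ is nonincreasing with limit $b$. Therefore $b=\min F_v$, and this holds for every such pair of points.

The set $Y_v=\{F_v=b\}$ is closed and convex. By analyticity it contains the whole geodesic through any two of its points. It is therefore a complete totally geodesic submanifold, and its boundary contains the set in the statement. If $Y_v=\X$, then $v$ is fixed by all conjugates of $A$, hence by $G$, which is excluded.

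Finally, $\gamma Y_v=Y_{\gamma v}$. If this submanifold meets a given compact set, then $\|\gamma v\|$ is bounded by a constant depending on $b$ and on that set. This leaves finitely many vectors $\gamma v$.
\end{proof}

\subsection{Lattices}
We use two known results. The first describes the unipotent flows.

\begin{teo}[Ratner \cite{Rat}, Dani--Margulis \cite{DM}]\label{ratner}
There is a countable family $\cH$ of proper nontrivial closed connected subgroups of $G$ with the following properties.
\begin{itemize}
\item[(a)] An ergodic invariant probability measure on $G/\Gamma$ for a nontrivial unipotent one-parameter subgroup $U$ either equals $\mu$, or is supported on an orbit $gH\Gamma/\Gamma$ with $H\in\cH$ and $U\subset gHg^{-1}$.
\item[(b)] If $H\in\cH$ and $p_H\in V$ spans the top exterior power of its Lie algebra, then $\cD_H=\Gamma p_H$ is closed and discrete.
\end{itemize}
\end{teo}

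The second is the description of the cusps \cite{GR}. There is a locally finite, $\Gamma$-invariant family of disjoint open horoballs whose complement is cocompact. Let $p_N$ span the top exterior power of $\n$. Each of these horoballs has the form $\{g^{-1}o:\|gv\|<1\}$ for a pair of vectors $\pm v\in\R\cdot Gp_N$. These vectors form a closed, discrete and $\Gamma$-invariant set $\cC$, which is empty if $\Gamma$ is cocompact. The sets
\[
\cK_u=\{g\Gamma:\|gv\|\ge e^{-Qu}\text{ for every }v\in\cC\},\qquad u\ge0,
\]
are compact, and $a_t\cK_0\subset\cK_{|t|}$.

The lines of the closed cone $\R\cdot Gp_N$ correspond to the points of $\partial\X$. Only two of them are preserved by $A$, and they have weights $\pm Q$. So the cone contains no nonzero vector of weight zero, and compactness gives
\begin{equation}\label{cone}
\|y\|\le C(\|y_+\|+\|y_-\|)\qquad\text{for every }y\in\R\cdot Gp_N.
\end{equation}

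\begin{defi}
The {\em exceptional set} $\cS$ consists of the points $x\in N$ such that $(xv)_+=0$ for some $v\in\cC\cup\bigcup_{H\in\cH}\cD_H$.
\end{defi}

Since $\g$ is simple, none of these vectors is fixed by $G$. By Lemma~\ref{sphere}, the Borel set $\cS$ is covered by countably many points and $\Gamma$-closed subspheres.

\section{Blow-up of curves and equidistribution}

Let $I=[0,1]$ and let $\f:I\to N$ be a $C^{1,\alpha}$ immersion, with $0<\alpha\le1$. We write
\[
\f'(s)\f(s)^{-1}=X_1(s)+X_2(s),\qquad X_j(s)\in\n_j.
\]
Following \cite{MV}, a point $s$ has {\em degree} $2$ if $X_2(s)\ne0$, and degree $1$ otherwise.

\begin{defi}
A compact set $E\subset I$ is a {\em regular piece} if all its points have the same degree $j$ and the following holds with $X=X_j$. There is a bounded nondecreasing function $\eta$, with $\eta(0^+)=0$, such that
\begin{equation}\label{blow}
a_r\f(s')\f(s)^{-1}a_{-r}=\exp\big(\sigma X(s)+\rho\big),\qquad |\rho|\le C_Te^{-\alpha r}+\eta(Te^{-r})\sigma^2,
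\end{equation}
whenever $T\ge1$, $r\ge0$, $s,s'\in E$ and $\sigma=e^{jr}(s'-s)\in[-T,T]$.
\end{defi}

On a regular piece $X$ is $\alpha$-H\"older and bounded away from zero. Compact subsets of regular pieces are regular pieces.

\begin{lem}\label{pieces}
Every compact subset of $\{X_2\ne0\}$, or of the interior of $\{X_2=0\}$, is a regular piece. If $\alpha=1$, then countably many regular pieces cover almost all of $I$.
\end{lem}

\begin{proof}
Write $\f(s+h)\f(s)^{-1}=\exp(W(h)+Z(h))$, with $W(h)\in\n_1$ and $Z(h)\in\n_2$. Since $N$ has step two,
\[
W'(h)=X_1(s+h),\qquad Z'(h)=X_2(s+h)-\tfrac12[W(h),W'(h)].
\]
Integrating, we obtain, uniformly in $s$,
\begin{equation}\label{taylor}
W(h)=hX_1(s)+O(|h|^{1+\alpha}),\qquad Z(h)=\int_s^{s+h}X_2+O(|h|^{2+\alpha}).
\end{equation}
The left side of \eqref{blow} is $\exp(e^rW(h)+e^{2r}Z(h))$, where $h=e^{-jr}\sigma$.

If $j=2$, then $e^rW(h)=O(e^{-r})$ and $e^{2r}Z(h)=\sigma X_2(s)+O(e^{-2\alpha r})$, with constants depending on $T$. So \eqref{blow} holds with $\eta=0$.

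If $j=1$, then \eqref{taylor} gives the estimate in \eqref{blow} with
\[
\eta(u)=\sup\Big\{h^{-2}\Big|\int_s^{s+h}X_2\Big|:\ s\in E,\ s+h\in I,\ 0<|h|\le u\Big\}.
\]
When $E$ lies in the interior of $\{X_2=0\}$, this function is bounded and vanishes for small $u$. When $\alpha=1$ it is bounded because $X_2$ is Lipschitz and vanishes on $E$. In that case we also have $X_2'(s)=0$ at almost every zero $s$ of $X_2$, so the quotient defining $\eta$ tends to zero there as $h\to0$. By Egorov's theorem, the convergence is uniform on compact sets that exhaust almost all of $\{X_2=0\}$.
\end{proof}

We now fix a regular piece $E$ and set
\[
\theta=\tfrac14\,\alpha\,3^{-2Q}.
\]
The next estimate is the core of the proof.

\begin{lem}\label{key}
Let $\cD\subset V$ be closed, discrete and $\Gamma$-invariant, and let $R\ge1$. For $0\le m\le r$, let $B(r,m)$ be the set of $s\in E$ such that $a_r\f(s)\Gamma\in\cK_1$ and, for some $v\in\cD$, the vector $y=a_r\f(s)v$ satisfies
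\begin{equation}\label{three}
\|y\|\le R,\qquad \|y_+\|\le Re^{-m},\qquad \|y_-\|\ge R^{-1}e^{-\theta m}.
\end{equation}
Then $|B(r,m)|\le Ce^{-\theta m}$, where $C$ does not depend on $r$ and $m$.
\end{lem}

\begin{proof}
We may assume that $m$ is large. Cover $I$ by at most $Ce^{jr}$ intervals of length $e^{-jr}$. Let $J$ be one of them, and suppose that it contains a point $s_0\in B(r,m)$.

By \eqref{blow}, every $v$ satisfying \eqref{three} at a point of $E\cap J$ also satisfies $\|a_r\f(s_0)v\|\le CR$. Since $a_r\f(s_0)\Gamma$ lies in the compact set $\cK_1$, the number of these vectors is bounded independently of $r$ and $J$. It therefore suffices to fix $v$ and to prove that the set $S$ of points of $E\cap J$ where \eqref{three} holds has measure at most $Ce^{-\theta m}|J|$.

Put $y(s)=a_r\f(s)v$ and $f_k(s)=(X(s_0)^ky(s))_+$. Let $s,s'\in S$ and $\sigma=e^{jr}(s'-s)$. From \eqref{blow} and the H\"older continuity of $X$ we get
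\[
y(s')=y(s)+\sigma X(s_0)y(s)+O(\sigma^2+e^{-\alpha r}).
\]
Hence, for $0\le k<2Q$,
\begin{equation}\label{step}
f_k(s')=f_k(s)+\sigma f_{k+1}(s)+O(\sigma^2+e^{-\alpha r}).
\end{equation}
Define the increasing sequence $\delta_k=\exp(-3^{-k}\alpha m/2)$. It satisfies
\[
\delta_k=\delta_{k+1}^3,\qquad \delta_0\ge e^{-\alpha r},\qquad \delta_{2Q}=e^{-2\theta m}.
\]
Since $m$ is large, \eqref{three} and Lemma~\ref{sl2} show that on $S$ we have $\|f_0\|\le\delta_0$ and $\max_{1\le k\le2Q}\|f_k\|>\delta_{2Q}$. Thus $S$ is the union of the sets
\[
S_k=\{s\in S:\|f_k(s)\|\le\delta_k,\ \|f_{k+1}(s)\|>\delta_{k+1}\},\qquad 0\le k<2Q.
\]
If $s,s'\in S_k$, then \eqref{step} gives $|\sigma|\delta_{k+1}\le C_1(\delta_{k+1}^3+\sigma^2)$. Consequently
\[
|\sigma|\le\frac{\delta_{k+1}}{2C_1}\quad\Longrightarrow\quad|\sigma|\le2C_1\delta_{k+1}^2 .
\]
So every interval of length $\delta_{k+1}|J|/(2C_1)$ meets $S_k$ in a set of diameter at most $2C_1\delta_{k+1}^2|J|$. It follows that $|S_k|\le C\delta_{k+1}|J|\le Ce^{-2\theta m}|J|$.
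\end{proof}

From now on we also assume that $\f(E)\cap\cS=\emptyset$. When $s$ and $v$ are understood, we write $y_t=a_t\f(s)v$.

\begin{rem}\label{early}
Let $\cD$ be $\cC$ or one of the sets $\cD_H$, and fix $r_0$ and $R$. Only finitely many $v\in\cD$ satisfy $\|y_t\|\le R$ for some $s\in E$ and $t\in[0,r_0]$. For each of them, $\|(\f(s)v)_+\|$ has a positive minimum on the compact set $E$. By \eqref{scale}, there is then a time after which $\|y_t\|>R$ for all these vectors and all $s\in E$.
\end{rem}

Our first application of Lemma~\ref{key} controls the time spent in the cusps.

\begin{lem}\label{cusp}
For every $\ep>0$ there are a compact set $E'\subset E$, with $|E\setminus E'|<\ep$, and constants $C,c>0$ such that, for $0\le u\le\tau$,
\begin{equation}\label{cuspest}
\big|\{s\in E':a_t\f(s)\Gamma\notin\cK_0\text{ for every }t\in[\tau,\tau+u]\}\big|\le Ce^{-cu}.
\end{equation}
\end{lem}

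\begin{proof}
We use the sets $B(r,m)$ associated with $\cC$ and with a large constant $R$, which depends only on $Q$ and on the constant in \eqref{cone}. By Lemma~\ref{key} there is $r_0$ such that the union of the sets $B(r,r)$, over the integers $r\ge r_0$, has measure less than $\ep$. Choose a compact $E'\subset E$ disjoint from this union, with $|E\setminus E'|<\ep$.

By enlarging $C$ we may assume that $u$, and hence $\tau$, is large. Let $s$ belong to the set in \eqref{cuspest}. The horoballs are disjoint, so a single $v\in\cC$ satisfies $\|y_t\|<1$ on $[\tau,\tau+u]$. By Remark~\ref{early}, we have $\|y_t\|>1$ on $[0,r_0]$. Let $\tau_0\in(r_0,\tau)$ be the last time before $\tau$ with $\|y_{\tau_0}\|=1$, and put $r=\lfloor\tau_0\rfloor$.

At time $\tau_0$ the geodesic is on the boundary of a horoball, so $a_{\tau_0}\f(s)\Gamma\in\cK_0$ and $a_r\f(s)\Gamma\in\cK_1$. Moreover, \eqref{scale} gives
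\[
e^{-Q}\le\|y_r\|\le e^Q,\qquad \|(y_r)_+\|\le e^{-(\tau+u-r)}\le e^{-u}.
\]
Since $u$ is large, \eqref{cone} yields $\|(y_r)_-\|\ge1/R$. Therefore $s\in B(r,m)$, where $m=\min\{r,\tau+u-r\}$. As $s\notin B(r,r)$, we must have $m=\tau+u-r<r$. Summing the estimate of Lemma~\ref{key} over the integers $r\le\tau$ for which this happens, we obtain the bound $Ce^{-\theta u}$.
\end{proof}

The second application keeps the curve away from the singular sets.

\begin{lem}\label{avoid}
Let $E'$ be as in Lemma~\ref{cusp}, let $H\in\cH$ and let $R\ge1$. Define
\[
A(t,\delta)=\{s\in E':\|y_t\|\le R\text{ and }\|(y_t)_-\|\le\delta\text{ for some }v\in\cD_H\}.
\]
Then $\lim_{\delta\to0}\limsup_{t\to+\infty}|A(t,\delta)|=0$.
\end{lem}

\begin{proof}
Fix a small $\delta$ and an integer $r_0\ge1$. Put $L=Q^{-1}\log(1/\delta)-1>0$, and let $t$ be large. Take $s\in A(t,\delta)$ and a corresponding vector $v$. Let $l$ be the least nonnegative integer such that $\|(y_l)_-\|\le1$. By \eqref{scale} we have $l\le t-L$ and
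\begin{equation}\label{window}
\|y_r\|\le R+1,\qquad\|(y_r)_+\|\le Re^{-(t-r)}\qquad\text{for }l\le r\le t.
\end{equation}
Remark~\ref{early} shows that $l\ge r_0$ when $t$ is large. In particular $\|(y_{l-1})_-\|>1$, so that
\begin{equation}\label{lower}
\|(y_r)_-\|\ge e^{-Q(r-l+1)}\qquad\text{for }r\ge l.
\end{equation}

We estimate the measure of the points $s$ that give rise to a fixed $l$. Set
\[
m=\tfrac12\min\{l,t-l\},\qquad u=\theta m/Q\le m.
\]
By Lemma~\ref{cusp}, the points whose orbit avoids $\cK_0$ during $[l,l+u]$ have measure at most $Ce^{-cu}$. For any other point there is an integer $r\in[l,l+u]$ with $a_r\f(s)\Gamma\in\cK_1$. We have $m\le r$ and $t-r\ge m$. Hence \eqref{window} and \eqref{lower} show that $s\in B(r,m)$, where this set is associated with $\cD_H$ and with the constant $\max\{R+1,e^Q\}$. By Lemma~\ref{key}, the total measure for this value of $l$ is at most
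\[
Ce^{-cu}+C(u+1)e^{-\theta m}\le C'e^{-c'\min\{l,t-l\}}.
\]
The constants do not depend on $l$, $t$, $r_0$ and $\delta$. Summing over $r_0\le l\le t-L$ we get
\[
\limsup_{t\to+\infty}|A(t,\delta)|\le C(e^{-c'r_0}+e^{-c'L}).
\]
It remains to let $r_0\to\infty$ and $\delta\to0$.
\end{proof}

We can now prove equidistribution on a regular piece. The second step below adapts an argument of \cite{Sh1}.

\begin{lem}\label{equi}
If $E$ is a regular piece and $\f(E)\cap\cS=\emptyset$, then
\[
\lim_{t\to+\infty}\int_Ef(a_t\f(s)\Gamma)\,ds=|E|\int f\,d\mu\qquad\text{for every }f\in C_c(G/\Gamma).
\]
\end{lem}

\begin{proof}
Since $\ep$ is arbitrary in Lemma~\ref{cusp}, it is enough to prove the statement for $E'$. Let $\nu_t$ be the image of Lebesgue measure on $E'$ under the map $s\mapsto(s,a_t\f(s)\Gamma)$. Let $\nu$ be a weak limit of $\nu_{t_i}$ on $E'\times G/\Gamma$, where $t_i\to+\infty$.

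STEP 1. If $a_t\f(s)\Gamma\notin\cK_u$, then the orbit avoids $\cK_0$ during $[t,t+u]$. Hence \eqref{cuspest} shows that no mass is lost in the limit. We can thus write $\nu=\int_{E'}\delta_s\otimes\nu^s\,ds$, where the $\nu^s$ are probability measures on $G/\Gamma$.

STEP 2. Fix $\sigma\in\R$ and $F\in C_c(E'\times G/\Gamma)$, and set $h=e^{-jt}\sigma$. By \eqref{blow} and uniform continuity, the difference
\[
F\big(s,\exp(\sigma X(s))a_t\f(s)\Gamma\big)-F\big(s+h,a_t\f(s+h)\Gamma\big)
\]
tends to zero as $t\to+\infty$, uniformly for $s\in E'\cap(E'-h)$. The measure of this set tends to $|E'|$. Therefore $\nu$ is invariant under $(s,y)\mapsto(s,\exp(\sigma X(s))y)$. Using rational values of $\sigma$, we conclude that $\nu^s$ is invariant under $U_s=\exp(\R X(s))$ for almost every $s$.

STEP 3. For $H\in\cH$, consider
\[
\mathcal N_H=\{g\Gamma:(gv)_-=0\text{ for some }v\in\cD_H\}.
\]
The conditions $\|gv\|<R$ and $\|(gv)_-\|<\delta$, for some $v\in\cD_H$, define an open subset of $G/\Gamma$. The $\nu$-measure of its product with $E'$ is at most $\limsup_t|A(t,\delta)|$. Letting $\delta\to0$ and then $R\to\infty$, we deduce from Lemma~\ref{avoid} that $\nu(E'\times\mathcal N_H)=0$. Since $\cH$ is countable, for almost every $s$ all the sets $\mathcal N_H$ are $\nu^s$-null.

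Suppose that $U_s\subset gHg^{-1}$ and $g'\in gH$. Then $X(s)$ acts nilpotently on $V$ and preserves the line of $g'p_H$, so it annihilates this vector. Lemma~\ref{sl2} gives $(g'p_H)_-=0$. Thus $gH\Gamma/\Gamma\subset\mathcal N_H$. By Theorem~\ref{ratner}, almost every ergodic component of $\nu^s$ equals $\mu$. Hence $\nu^s=\mu$ for almost every $s$, for every choice of the limit $\nu$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{holder}]
Assume that the $\Gamma$-closed subspheres are $\lambda$-null. As $\lambda$ has no atoms, we have $\lambda(\cS)=0$. We write $\lambda$ as a countable sum of measures $\Phi_*(\varrho\,du)$, where $\varrho\ge0$ is integrable and $\Phi:[0,1]^p\to\Sigma$ is a local parametrization of class $C^{1,1}$, or of class $C^{1,\alpha}$ in Theorem~\ref{holder}. In the latter case we arrange that either the image of $\Phi$ lies in the interior of $\Sigma_0$, or $\partial_1\Phi$ is nowhere horizontal. This is possible because the boundary of $\Sigma_0$ is $\lambda$-null.

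For almost every $u'\in[0,1]^{p-1}$, the function $\varrho(\cdot,u')$ is integrable and vanishes almost everywhere on $\f^{-1}(\cS)$, where $\f=\Phi(\cdot,u')$. By Lemma~\ref{pieces} and inner regularity, it can be approximated in $L^1$ by linear combinations of characteristic functions of regular pieces disjoint from $\f^{-1}(\cS)$. Lemma~\ref{equi} then gives
\[
\int_0^1f(a_t\Phi(s,u')\Gamma)\,\varrho(s,u')\,ds\longrightarrow\int_0^1\varrho(s,u')\,ds\int f\,d\mu .
\]
Dominated convergence shows that $\lambda$ equidistributes.

Conversely, suppose that $\lambda(\partial Y)>0$ for a $\Gamma$-closed subsphere. The image of $Y$ in $\Gamma\backslash\X$ is closed and has volume zero, so the volumes of its closed $\ep$-neighbourhoods tend to zero with $\ep$. For $x\in\partial Y$, the distance from $x^{-1}a_{-t}o$ to $Y$ tends to zero. Hence each of these neighbourhoods asymptotically receives mass at least $\lambda(\partial Y)$, and $\lambda$ does not equidistribute.
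\end{proof}

\begin{proof}[Proof of Corollary~\ref{geom}]
The visual map from $p$ is a diffeomorphism onto $\partial\X$, and it carries $\lambda$ to a measure on $N$ as in Theorem~\ref{main}. The ray from $p$ to $x\in N$ is strongly asymptotic to $t\mapsto x^{-1}a_{-t-b(x)}o$, where $b$ is continuous and the rays have the same speed. Split $N$ into countably many Borel sets on which $b$ is nearly constant. We conclude by applying Theorem~\ref{main} to the normalized restrictions of the measure, and by using uniform continuity of the test functions.
\end{proof}

\section{Some curves below the Lipschitz threshold}

In this section we prove Theorem~\ref{sharp}. We start from a fixed horizontal curve and change only its central coordinate.

Let $q=\dim\n_1$ and identify $\n_1$ with $\R^q$. Choose $b_1,\dots,b_q\in\R$ linearly independent over $\mathbb Q$, and put
\[
w(s)=(e^{b_1s},\dots,e^{b_qs}).
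\]
Let $\psi=\exp(w+z)$, where $z:[0,1]\to\n_2$ solves $z'=-\frac12[w,w']$. Then $\psi$ is analytic and $\psi'\psi^{-1}=w'$. Fix $Z\in\n_2\setminus\{0\}$ and, for $\zeta\in C^1([0,1])$, define
\[
\f_\zeta(s)=\exp(\zeta(s)Z)\,\psi(s).
\]
Each of these curves is an embedding, because $w$ is one.

\begin{lem}\label{finite}
Each curve $\f_\zeta$ meets every subsphere in a finite set.
\end{lem}

\begin{proof}
By the classification of totally geodesic submanifolds \cite{Wolf}, a proper one has dimension at most $2n-2$, $4n-4$ or $8$ in the complex, quaternionic and octonionic case, respectively. In each case this bound equals $q$. So a subsphere intersects $N$ in a semialgebraic set of dimension less than $q$. Its projection to $\n_1$ is contained in the zero set of a nonzero polynomial $P$. By the choice of the $b_i$, the analytic function $P\circ w$ is not identically zero, so it has finitely many zeros in $[0,1]$.
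\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
We give $G/\Gamma$ the distance $d$ induced by a right invariant Riemannian metric on $G$. Set $\ep_k=2^{-k}\ep$, and start from $\zeta_0=0$, $E_0=[0,1]$ and $t_0=0$. We construct smooth functions $\zeta_k$, finite unions of closed intervals $E_k\subset E_{k-1}$, and times $t_k\ge t_{k-1}+1$, with the following properties.
\begin{itemize}
\item[(a)] $\zeta_k$ is constant on each interval of $E_k$, and $|E_{k-1}\setminus E_k|<\ep_k$.
\item[(b)] $d(a_{t_k}\f_{\zeta_k}(s)\Gamma,y_0)<2/k$ for every $s\in E_k$.
\item[(c)] The function $\beta=\zeta_k-\zeta_{k-1}$ satisfies
\[
|\beta|\le2^{-k}e^{-2t_{k-1}},\qquad|\beta'|\le2^{-k},\qquad|\beta'(s)-\beta'(s')|\le2^{-k}\omega(|s-s'|).
\]
\end{itemize}
Suppose that step $k-1$ has been completed, and write $\f=\f_{\zeta_{k-1}}$.

STEP 1. By Moore's theorem \cite{Moo}, the flow $\exp(\R Z)$ is ergodic on $G/\Gamma$. Hence there is $\Lambda$ such that the open set
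\[
O=\{y:d(\exp(cZ)y,y_0)<1/k\text{ for some }|c|<\Lambda\}
\]
has measure greater than $1-\ep_k/4$. By Lemma~\ref{finite}, Theorem~\ref{main} applies to the smooth curve $\f$. For all large $t$ we therefore have
\begin{equation}\label{most}
|\{s\in[0,1]:a_t\f(s)\Gamma\notin O\}|<\ep_k/3.
\end{equation}

STEP 2. For a small $\kappa>0$ and large $t$, divide $E_{k-1}$ into intervals $J$ whose lengths are between $\kappa e^{-t}$ and $2\kappa e^{-t}$. On each of them $\f$ has the same increments as $\psi$. By \eqref{taylor}, for $s,s'\in J$ the element $a_t\f(s)\f(s')^{-1}a_{-t}\in N$ is at distance at most $C\kappa$ from the identity. We fix $\kappa$, independently of $t$, so that $C\kappa<1/k$.

Call $J$ {\em good} if it contains a point $s_J$ with $a_t\f(s_J)\Gamma\in O$. In this case choose $|c_J|<\Lambda$ as in the definition of $O$. By \eqref{most}, the other intervals have total length less than $\ep_k/3$.

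Fix $\chi\in C_c^\infty((0,1))$ with values in $[0,1]$ and equal to $1$ on $[\ep_k/4,1-\ep_k/4]$. Let $\chi_J$ be its affine copy on $J$, and let $J^*\subset J$ correspond to $[\ep_k/4,1-\ep_k/4]$. Define
\[
\beta=e^{-2t}\sum_{J\text{ good}}c_J\chi_J,\qquad\zeta_k=\zeta_{k-1}+\beta,\qquad E_k=\bigcup_{J\text{ good}}J^*.
\]
Then (a) holds. If $s\in J^*$, then, since $Z$ is central in $\n$,
\[
a_t\f_{\zeta_k}(s)=\big(a_t\f(s)\f(s_J)^{-1}a_{-t}\big)\exp(c_JZ)\,a_t\f(s_J).
\]
This proves (b) with $t_k=t$.

STEP 3. There is a constant $C_k$, independent of $t$, such that
\[
|\beta|\le C_ke^{-2t},\qquad|\beta'|\le C_ke^{-t},\qquad|\beta''|\le C_k.
\]
Since $\omega$ is nondecreasing, it follows that
\[
\frac{|\beta'(s)-\beta'(s')|}{\omega(|s-s'|)}\le2C_k\sup_{0<u\le e^{-t}}\frac{u}{\omega(u)}.
\]
By the assumption on $\omega$, the right side tends to zero as $t\to+\infty$. So (c) holds if $t_k=t$ is large enough, and the induction is complete.

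By (c), the functions $\zeta_k$ converge in $C^1$ to a function $\zeta$ whose derivative has modulus of continuity $\omega$. Thus $\f_\zeta$ satisfies (i), and (ii) follows from Lemma~\ref{finite}. The compact set $E=\bigcap_kE_k$ has measure at least $1-\ep$. Finally, (c) gives $|\zeta-\zeta_k|\le2^{-k}e^{-2t_k}$. Together with (b), this yields
\[
d(a_{t_k}\f_\zeta(s)\Gamma,y_0)\le2/k+C2^{-k}\qquad\text{for every }s\in E,
\]
which proves (iii).
\end{proof}

\begin{rem}
All the points of $E$ have degree one, since every $\zeta_k'$ vanishes there. When $\omega(u)=u^\alpha$, Theorem~\ref{holder} shows that almost every point of $E$ is a limit of points of degree two. The projection of the curve to $\n_1$ is analytic. The failure of equidistribution is caused entirely by the central displacements made in the gaps of $E$.
\end{rem}

\end{document}
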